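\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\en}{\mathsf e}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Exponential moments, large gaps and\\ optimal global rigidity for Coulomb gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the optimal global rigidity of the Coulomb gas in every dimension $d\ge2$ and at every temperature, on the torus and in the bulk of a confined gas. With probability tending to one, the smallest maximal displacement needed to transport the particles onto the equilibrium measure is exactly the radius of the largest hole. In microscopic units this radius is $(c\log N)^{1/(d+2)}+o(1)$, with an explicit constant $c$. We also obtain large gap asymptotics down to the microscopic scale, and we prove the Jancovici--Lebowitz--Manificat law, including its constant, for charge fluctuations between surface order and volume order. All of these results follow from one exponential moment estimate for the electric energy.
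\end{abstract}

\section{Introduction and statement of results}

A point process is globally rigid if all of its points are simultaneously close to deterministic positions. On the line the points can be ordered, and rigidity is governed by the exponential moments of the counting function. Charlier \cite{Ch} computed these moments for the Bessel process and interpreted them as large gap probabilities of a thinned process. Charlier and Claeys \cite{CC} used them to bound the displacement of the $k$-th point by an explicit multiple of $\log k$ mean spacings. For Hermitian random matrices, optimal bounds of this kind were proved in \cite{CFLW}. Here we study exponential moments, large gaps and global rigidity for Coulomb gases in dimension $d\ge2$. The points can no longer be ordered, and in general there is no determinantal structure.

\paragraph{Coulomb gas.} Fix $d\ge2$ and $\beta>0$. Let $\omega_d$ be the volume of the unit ball, and put $\ell=N^{1/d}$. Let $g(x)=-\frac1{2\pi}\log|x|$ if $d=2$ and $g(x)=|x|^{2-d}/(d(d-2)\omega_d)$ if $d\ge3$, so that $-\Delta g=\delta_0$. We consider $N$ particles with joint density proportional to $e^{-\beta H}$, where
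\begin{equation}
H=\sum_{i<j}G(x_i-x_j)+\sum_iV(x_i),
\end{equation}
in either of the following settings.
\begin{itemize}
\item[(T)] The particles lie on the torus $(\R/\ell\mathbb Z)^d$, $G$ solves $-\Delta G=\delta_0-1/N$, and $V=0$. We let $\mu$ be Lebesgue measure, $m\equiv1$ its density, and $K_N$ the whole torus.
\item[(E)] The particles lie in $\R^d$, $G=g$ and $V(x)=\ell^2U(x/\ell)$, where $U$ is continuous and $U(z)/\log|z|\to+\infty$ as $z\to\infty$. Let $\mu_U$ be the probability measure minimizing $\frac12\iint g(x-y)\,d\nu\,d\nu+\int U\,d\nu$, and put $\mu(A)=N\mu_U(A/\ell)$. Let $K$ be the closure of a bounded Lipschitz domain, contained in the interior of $\supp\mu_U$. We assume that $U$ is $C^3$ with $\Delta U>0$ near $K$, and put $K_N=\ell K$. Near $K_N$, the measure $\mu$ has density $m(x)=\Delta U(x/\ell)$.
\end{itemize}
In both cases the distance between neighbouring particles is of order $1$. For $d=2$ the usual Dyson index is $\beta/2\pi$. Thus (E) with $\beta=4\pi$ is the random normal matrix model, and $U=|z|^2/4$ gives the Ginibre ensemble. We write
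\[
X=\sum_i\delta_{x_i},\qquad F(\phi)=\int\phi\,d(X-\mu),\qquad m_0=\min_{K_N}m,\qquad \kappa=\frac{\omega_d}{2d(d+2)}.
\]
The only earlier result on the gas that we use is the macroscopic large deviation principle \cite{CGZ,GZ,SerL}, in the following form. For every $\delta>0$ there is $c>0$ such that, for large $N$,
\begin{equation}\label{LDP}
\PP\Big(\sup_\psi|F(\psi(\cdot/\ell))|>\delta N\Big)\le e^{-c\ell^{d+2}},
\end{equation}
where the supremum is over $1$-Lipschitz functions with $|\psi|\le1$.

\paragraph{Global rigidity.} An \emph{allocation of range $r$} is a family of disjoint Borel sets $C_i\subset B(x_i,r)$ which cover $K_N$ up to a null set and satisfy $\mu(C_i)\le1$, with equality whenever $x_i\in K_N$. Define
\[
\mathcal W_N=\inf\{r:\text{ an allocation of range $r$ exists}\},\qquad \mathcal R_N=\max_{y\in K_N}\min_i|y-x_i|.
\]
On the torus, $\mathcal W_N$ is the $\infty$-Wasserstein distance between $X$ and $\mu$, and in (E) it is the bulk version of that distance. It replaces the largest deviation of an ordered point from its classical location. The number $\mathcal R_N$ is the radius of the largest hole, and clearly $\mathcal W_N\ge\mathcal R_N$.

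\paragraph{Known results.} \emph{1) Rigidity.} For independent uniform points, $\mathcal W_N$ is of order $(\log N)^{3/4}$ if $d=2$ \cite{LeSh} and $(\log N)^{1/d}$ if $d\ge3$ \cite{SY}. For Coulomb gases and the Ginibre ensemble, Wasserstein distances of finite order are estimated in \cite{CHM,Jal,BDG}. Matchings with good tails have been constructed for the zeros of the Gaussian entire function \cite{ST,NSV} and for perturbed lattices \cite{ESY}. In determinantal cases, the largest hole and the largest gap are studied in \cite{AZ,Mor}. To our knowledge, the asymptotics of $\mathcal W_N$ were not known even for the Ginibre ensemble.

\medskip
\emph{2) Large gaps and charge fluctuations.} Jancovici, Lebowitz and Manificat \cite{JLM} predicted the probability that the number of particles in a disk of radius $R$ deviates from its mean by $R^\alpha$. For every $\beta$, minus its logarithm should grow like $R^{2\alpha-1}$, $R^{3\alpha-2}$ and $R^{2\alpha}\log R$ in the ranges $\frac12<\alpha<1$, $1<\alpha<2$ and $\alpha>2$. The last two regimes come with constants given by electrostatics. For the Ginibre ensemble and related determinantal models, these probabilities and the gap probabilities are known precisely \cite{For,Shi,FL,Ch2}. For general $\beta$, sharp asymptotics are known for macroscopic holes \cite{Adh}. At smaller scales we know only of upper bounds without the sharp constant \cite{AS,Tho,Leb2}, and of results for a hierarchical model \cite{NY}. Exponential moments of smooth linear statistics living on a single scale are obtained in \cite{LS,BBNY2,Ser}.

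\paragraph{Main result on global rigidity.} Put $\epsilon_R=R^{-1}\log R$ if $d=2$, and $\epsilon_R=R^{-1/(d-1)}$ if $d\ge3$.

\begin{theorem}\label{thm:rig}
Let $d\ge2$ and $\beta>0$. In both settings there is a constant $C$ such that, with probability tending to $1$ as $N\to\infty$,
\begin{equation}
\mathcal W_N=\mathcal R_N\qquad\text{and}\qquad|\mathcal W_N-r_*|\le C\epsilon_{r_*},\qquad\text{where}\quad r_*=\bigg(\frac{\log N}{\beta\kappa m_0^2}\bigg)^{\frac1{d+2}}.
\end{equation}
\end{theorem}

\begin{remark}
On the torus with $N=n^d$, the best labelling of the particles by the lattice points $k\in(\mathbb Z/n\mathbb Z)^d$ therefore satisfies $\max_k|x_k-k|=r_*+O(1)$. For the Ginibre ensemble, normalized to fill the unit disk, the optimal bulk displacement is $N^{-1/2}\big((4\log N)^{1/4}+o(1)\big)$.
\end{remark}

\begin{remark}
The identity $\mathcal W_N=\mathcal R_N$ fails on the line. There the largest displacement is of order $\log N$ \cite{CFLW}, while the largest gap is of order $\sqrt{\log N}$ \cite{BB}. In (E) the restriction to the bulk is necessary, because the outermost Ginibre eigenvalue lies at distance of order $\sqrt{\log N}$ from the support of $\mu$ \cite{Rid}.
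\end{remark}

\paragraph{Main results on large gaps and exponential moments.} For $z\in K_N$ we write $B_t=B(z,t)$.

\begin{theorem}\label{thm:gap}
There are $R_0,c>0$ such that, uniformly for large $N$, $z\in K_N$ and $R_0\le R\le c\ell$,
\begin{equation}
\log\PP\big(X(B_R)=0\big)=-\beta\kappa\,m(z)^2R^{d+2}+O\big(R^{d+1}\epsilon_R+R^{d+3}/\ell\big).
\end{equation}
\end{theorem}

For $d=2$ the error term $R^2\log R$ cannot be improved in general, since such a term is present for the Ginibre ensemble \cite{For}. The next theorem has an error controlled by the set on which the test function varies. That set may be much thinner than the support.

\begin{theorem}\label{thm:exp}
Let $w=w_N\to\infty$ with $w=o(\ell)$. Let $\phi=\phi_N$ be Lipschitz functions with $|\nabla\phi|\le w$, supported within distance $o(\ell)$ of $K_N$. Let $D$ be the $w$-neighbourhood of $\supp\nabla\phi$. Then
\begin{equation}\label{exp}
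\log\EE\,e^{\beta F(\phi)}\le\frac\beta2\int|\nabla\phi|^2+o\big(w^2|D|\big).
\end{equation}
Equality holds if $m-\Delta\phi$ is bounded above and below by positive constants on $\supp\phi$.
\end{theorem}

For $a,b>0$, let $\varphi_{a,b}$ be the compactly supported Lipschitz function of $t=|x-z|$ whose derivative is $(t^d-b^d)/(dt^{d-1})$ between $a$ and $b$, and zero elsewhere. Its Laplacian is $1$ on the annulus, plus a negative measure on $\partial B_a$. Put
\[
J(a,b)=\frac12\int|\nabla\varphi_{a,b}|^2=\frac{\omega_d}{2d}\bigg|\int_b^a(t^d-b^d)^2\,t^{1-d}\,dt\bigg|.
\]

\begin{theorem}\label{thm:JLM}
Let $z\in K_N$, $R$ and $R'$ depend on $N$. Assume that $R=o(\ell)$, that $|R-R'|\to\infty$, and that $R'/R$ is bounded away from $0$ and $\infty$. Let $\mathcal A$ be the event $X(B_R)\ge\mu(B_{R'})$ if $R'>R$, and the event $X(B_R)\le\mu(B_{R'})$ if $R'<R$. Then
\[
\log\PP(\mathcal A)\sim-\beta\,m(z)^2J(R,R').
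\]
In particular, if $R^{d-1}\ll q\ll R^d$, then for either sign
\begin{equation}
\log\PP\big(\pm(X(B_R)-\mu(B_R))\ge q\big)\sim-\frac{\beta\,q^3}{6\,m(z)\,|\partial B_R|^2}.
\end{equation}
\end{theorem}

For $d=2$ this proves the prediction of \cite{JLM} for $1<\alpha\le2$ and every $\beta$. The regimes $\alpha\le1$ and $\alpha>2$ are not treated here.

If each particle is removed independently with probability $s=e^u<1$, then the probability of a gap on $B_R$ is $\EE\,e^{uX(B_R)}$. So the following corollary also gives large gap asymptotics for the thinned gas.

\begin{corollary}
If $z\in K_N$, $R=o(\ell)$ and $1\ll|u|\ll R^2$, then
\[
\log\EE\,e^{uX(B_R)}=u\,\mu(B_R)+\Big(\frac23+o(1)\Big)\sqrt{\frac{2m(z)}\beta}\;|\partial B_R|\,|u|^{3/2}.
\]
\end{corollary}

\begin{proof}
Write $m=m(z)$ and $S=|\partial B_R|$. Choose $R'$ so that $\phi=m\varphi_{R,R'}$ equals $u/\beta$ at $z$. Then $w=|R-R'|\sim\sqrt{2|u|/(\beta m)}$ and $\beta\phi\ge u\one_{B_R}$. Both $\int(\beta\phi-u\one_{B_R})\,d\mu$ and $\frac\beta2\int|\nabla\phi|^2$ are asymptotic to $\beta m^2Sw^3/6$. By Theorem \ref{thm:exp}, $\log\EE\,e^{uF(\one_{B_R})}\le(1+o(1))\beta m^2Sw^3/3$. Restricting the expectation to the event $\mathcal A$ of Theorem \ref{thm:JLM} gives the lower bound $(1+o(1))(|u|mSw-\beta m^2Sw^3/6)$, which matches.
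\end{proof}

\paragraph{Outline.} Section \ref{sec:energy} contains the exponential moment estimate for the energy. Theorems \ref{thm:exp} and \ref{thm:JLM} are proved in Section \ref{sec:exp}. Theorem \ref{thm:gap} and the asymptotics of $\mathcal R_N$ are proved in Section \ref{sec:gap}. In Section \ref{sec:rig} we show that $\mathcal W_N=\mathcal R_N$.

\paragraph{Approach.} We condition on the particles outside some cubes and study the resulting equilibrium problem, scale by scale. This idea is due to Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY}; see \cite{Leb,AS} for local laws based on screening. As in \cite{LRY,Tho}, we use Newton's theorem to move particles. Combining the two gives an estimate that holds for \emph{every} exterior configuration, for many cubes at once, and with the sharp constant. For rigidity we use Hall's theorem together with a count of contours, as in \cite{LeSh}, and together with the electric potential, as in \cite{ST}. The new geometric step shows that any obstruction to an allocation, other than a hole, costs at least $cr^{d+1}$ more energy than a hole of radius $r$. Our probabilistic errors are $o(r^{d+1})$, which is why the identity is exact.

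\section{Conditional equilibrium measures and energy estimates}\label{sec:energy}

Let $\mathcal O_N$ be the torus in (T), and $\ell$ times a small fixed neighbourhood of $K$ in (E). Apart from \eqref{LDP}, this section and the proof of \eqref{exp} use only that
\begin{equation}\label{setting}
-\Delta(G*X+V)=X-\mu,\qquad\mu=m\,dx,\qquad0<m_1\le m\le m_2\qquad\text{on }\mathcal O_N.
\end{equation}
Let $\ell_0\le\ell/(100d)$ be a fixed multiple of $\ell$ such that the $100d\ell_0$-neighbourhood of $K_N$ lies in $\mathcal O_N$. Points within distance $\ell_0$ of $K_N$ are called \emph{bulk points}. Throughout, $N$ is large, and $c,C$ denote positive constants that do not depend on $N$ or on the scales involved.

For $0<\eta\le1$, let $\gamma_\eta$ be the uniform probability measure on $B(0,\eta)$, and let $\gamma_0=\delta_0$. Put
\[
X_\eta=X*\gamma_\eta,\qquad E_\eta=-\nabla(G*X_\eta+V),\qquad\en_\eta(A)=\int_A|E_\eta|^2.
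\]
For Lipschitz $\zeta$ with compact support in $\mathcal O_N$,
\begin{equation}\label{gauss}
\int\zeta\,d(X_\eta-\mu)=-\int\nabla\zeta\cdot E_\eta.
\end{equation}
By Newton's theorem, $\nabla(G*\gamma_\eta-G)$ vanishes outside $B(0,\eta)$. Since $\Delta G\le1/N$ and $\Delta V\le m_2$, we also have
\begin{equation}\label{newton}
G*\gamma_\eta\le G+C/N,\qquad V*\gamma_\eta\le V+C,
\end{equation}
the latter at distance at least $1$ from the complement of $\mathcal O_N$. Finally, $G-g$ has bounded oscillation on $B(0,2\sqrt d\,\ell_0)$.

Fix $\theta\in(0,\frac1{10}]$, on which the constants may depend. For a cube $Q=Q(z,L)=z+(-L,L)^d$, write
\[
Q^\circ=Q(z,(1-4\theta)L),\qquad Q'=Q(z,L-3),\qquad2Q=Q(z,2L).
\]
Note that $Q^\circ\supset Q(z,L/2)$. Let $0\le\chi_Q\le1$ be equal to $1$ on $Q(z,(1-2\theta)L)$ and to $0$ outside $Q(z,(1-\theta)L)$, with $|\nabla\chi_Q|\le1/(\theta L)$. All our cubes satisfy $2Q\subset\mathcal O_N$ and $L_0\le L\le\ell_0$, where $L_0$ is a large constant.

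\subsection{The basic estimate}

The following lemma is a form of the classical nondegeneracy of the obstacle problem \cite{Caf}.

\begin{lemma}\label{lem:obst}
There is $c_1\in(0,m_1/3)$ with the following property. Let $v\ge0$ be continuous on $Q'$, with $0\le\Delta v\le m_2$, and with $\Delta v\ge m_1$ on $\{v>0\}$. Then either $v\equiv0$ on $Q^\circ$, or $\int\chi_Q\Delta v\ge3c_1L^d$.
\end{lemma}

\begin{proof}
If $v>0$ throughout $Q^\circ$, this is clear. Otherwise we may assume that there is a point $x_0\in Q^\circ\cap\partial\{v>0\}$. Put $s=\theta L$.

If $v(x_1)>0$, the function $v-m_1|x-x_1|^2/2d$ is subharmonic on $\{v>0\}$, positive at $x_1$ and negative where $v=0$. By the maximum principle it is positive somewhere on $\partial B(x_1,s)$. Letting $x_1\to x_0$ gives $\sup_{B(x_0,s)}v\ge m_1s^2/2d$.

Since $v$ is nonnegative and subharmonic, its mean over $\partial B(x_0,2s)$ is therefore at least $cs^2$. As $v(x_0)=0$, Green's formula gives
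\[
cs^2\le\int_{B(x_0,2s)}\big(g(y-x_0)-g(2s)\big)\Delta v(y)\,dy,
\]
where $g(2s)$ is the value of $g$ at distance $2s$. For small $\delta$, the ball $B(x_0,\delta s)$ contributes at most $cs^2/2$. Outside this ball the kernel is at most $C_\delta s^{2-d}$. Hence $\int_{B(x_0,2s)}\Delta v\ge c's^d$, and $\chi_Q=1$ on $B(x_0,2s)$.
\end{proof}

Put $C_0=4^dm_2+1$. We call $Q$ \emph{regular} if
\[
X(Q)\le C_0L^d\qquad\text{and}\qquad F(\chi_Q)\ge-c_1L^d.
\]
This event depends only on the particles in $Q$. Our error terms are measured by
\[
\Xi(L,\eta)=L^d\big(\log(L/\eta)+\eta^{2-d}\big).
\]

\begin{proposition}\label{prop:key}
There are $c_2,C>0$ such that, for all disjoint cubes $Q_j=Q(z_j,L_j)$ and all $0<\eta\le1$,
\[
\EE\bigg[\prod_j\one_{\{Q_j\text{ regular}\}}\exp\Big(\frac\beta2\min\big\{\en_\eta(Q_j^\circ),\,c_2L_j^{d+2}\big\}\Big)\bigg]\le e^{C\Xi},\qquad\Xi=\sum_j\Xi(L_j,\eta).
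\]
\end{proposition}

\begin{proof}
\emph{Step 1: conditioning.} Let $\mathcal F$ be generated by the sets $I_j^+$ of labels of the particles in $Q_j$, and by the positions of all remaining particles. We condition on $\mathcal F$, and may assume that $|I_j^+|\le C_0L_j^d$.

Choose subsets $I_j\subset I_j^+$, and put $I=\bigcup_jI_j$, $n_j=|I_j|$ and $n=|I|$. Let $\Omega_I$ be the event that, for each $j$, the particles in $Q_j'$ are exactly those with labels in $I_j$. There are at most $e^{C\Xi}$ choices of $I$, so it suffices to bound the expectation restricted to one event $\Omega_I$. We may assume that $n_j\ge1$, since otherwise $Q_j$ is not regular.

Now condition also on the positions of the particles not in $I$, and call the resulting $\sigma$-field $\mathcal F_I$. We may assume that none of these particles lies in any $Q_j'$. The particles in $I$ then have density $e^{-\beta H_I}/Z_I$ on $\prod_jQ_j^{I_j}$, where
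\[
H_I=\sum_{i<i'\in I}G(x_i-x_{i'})+\sum_{i\in I}W(x_i),\qquad W=V+\sum_{i\notin I}G(\cdot-x_i).
\]
By \eqref{newton}, $W*\gamma_\eta\le W+C$ on the cubes, wherever the other particles are.

\medskip
\emph{Step 2: the mean field problem.} Let $\mathcal E(\sigma)=\frac12\iint G(x-y)\,d\sigma\,d\sigma+\int W\,d\sigma$. Let $\mathcal M$ be the set of positive measures with $\mathcal E(\sigma)<\infty$ that have mass $n_j$ on $\overline{Q(z_j,L_j-2)}$ for each $j$, and no other mass.

We use classical potential theory \cite{Lan}. Since $W$ is lower semicontinuous, $\mathcal E$ has a minimizer $\sigma_*$ in $\mathcal M$. By Frostman's conditions there are constants $\lambda_j$ such that $h_*=G*\sigma_*+W$ is at least $\lambda_j$ quasi-everywhere on the $j$-th closed cube, and at most $\lambda_j$ on its intersection with $\supp\sigma_*$. For $\sigma\in\mathcal M$ we have
\begin{equation}\label{quad}
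\mathcal E(\sigma)-\mathcal E(\sigma_*)=\int h_*\,d(\sigma-\sigma_*)+\frac12\int|\nabla G*(\sigma-\sigma_*)|^2,
\end{equation}
and the first term on the right is nonnegative.

On $\Omega_I$, the measure $X_{I,\eta}=\sum_{i\in I}\gamma_\eta(\cdot-x_i)$ belongs to $\mathcal M$. Put $f=G*(X_{I,\eta}-\sigma_*)$ and $G_0=G*\gamma_\eta*\gamma_\eta(0)$. By \eqref{newton} and \eqref{quad},
\begin{equation}\label{Hlow}
H_I\ge\mathcal E(X_{I,\eta})-\frac n2G_0-Cn\ge\mathcal E(\sigma_*)+\frac12\int|\nabla f|^2-\frac n2G_0-Cn\qquad\text{on }\Omega_I.
\end{equation}

For a bound in the other direction, take any $\sigma\in\mathcal M$. Let $\tilde\sigma_j$ be the part of $\sigma*\gamma_\eta$ in $Q_j$. Sample all particles independently, those in $I_j$ with law $\tilde\sigma_j/n_j$. The joint density is at most $(\omega_d\eta^d)^{-n}$. The mean of $H_I$ is
\[
\mathcal E(\sigma*\gamma_\eta)-\sum_j\frac1{2n_j}\iint G\,d\tilde\sigma_j\,d\tilde\sigma_j\le\mathcal E(\sigma)+Cn-\frac n2G_0+C\Xi.
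\]
Here we used \eqref{newton} and the bound $G_0-G(x)\le C(\log(L_j/\eta)+\eta^{2-d})$ for $|x|\le2\sqrt dL_j$. Let $S(\sigma)$ be the event that all particles in $I$ are within distance $\eta$ of $\supp\sigma$. Jensen's inequality gives
\begin{equation}\label{Zlow}
Z_I\ge Z_I\,\PP(S(\sigma)\,|\,\mathcal F_I)\ge\exp\Big(-\beta\mathcal E(\sigma)+\frac{\beta n}2G_0-C\Xi\Big).
\end{equation}
The volume of $\prod_jQ_j^{I_j}$ is at most $e^{C\Xi}$. Combining \eqref{Hlow} and \eqref{Zlow}, we obtain
\begin{align}
\EE\Big[\one_{\Omega_I}\exp\Big(\frac\beta2\int|\nabla f|^2\Big)\,\Big|\,\mathcal F_I\Big]&\le e^{C\Xi},\label{A}\\
\PP(\Omega_I\,|\,\mathcal F_I)&\le e^{C\Xi+\beta(\mathcal E(\sigma)-\mathcal E(\sigma_*))}\,\PP(S(\sigma)\,|\,\mathcal F_I).\label{B}
\end{align}

\medskip
\emph{Step 3: a dichotomy.} On $Q_j'$, the function $v=h_*-\lambda_j$ satisfies $\Delta v=\mu-\sigma_*$. It is the limit of its averages over small balls, so $v\ge0$ everywhere in $Q_j'$, and $v=0$ on $\supp\sigma_*$. By the continuity principle for potentials \cite{Lan}, $v$ is continuous. It is subharmonic on $\{v>0\}$, and the submean inequality is trivial where $v=0$. Hence $\Delta v\ge0$, and Lemma \ref{lem:obst} applies.

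If $v\equiv0$ on $Q_j^\circ$, then $E_\eta=-\nabla f$ on $Q_j^\circ$ by Newton's theorem. In this case $\int_{Q_j}|\nabla f|^2\ge\en_\eta(Q_j^\circ)$.

Otherwise $\int\chi_{Q_j}\,d(\mu-\sigma_*)\ge3c_1L_j^d$. If $Q_j$ is regular, smearing the particles changes $\int\chi_{Q_j}\,dX$ by $O(L_j^{d-1})$, and so
\[
\int\nabla\chi_{Q_j}\cdot\nabla f=\int\chi_{Q_j}\,d(X_{I,\eta}-\sigma_*)\ge c_1L_j^d.
\]
By the Cauchy--Schwarz inequality, $\int_{Q_j}|\nabla f|^2\ge c_2L_j^{d+2}$. The proposition now follows from \eqref{A}.
\end{proof}

\subsection{Irregular cubes}

By \eqref{gauss} with a cutoff function supported in $2Q$,
\begin{equation}\label{count}
X(Q)\le4^dm_2L^d+CL^{d/2-1}\en_1(2Q)^{1/2}.
\end{equation}
We call $Q$ \emph{calm} if $\en_1(2Q)\le c_3L^{d+2}$. We choose $c_3\le c_2$ so small that calm cubes are regular, which is possible by \eqref{count} and by \eqref{gauss} with $\zeta=\chi_Q$.

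Let $\mathcal T$ be the event that $\en_1$ of the $3d\ell_0$-neighbourhood of $K_N$ is at most $c_3(\ell_0/256)^{d+2}$. This neighbourhood is covered by a bounded number of cubes $Q^\circ$ with $L=\ell_0$. By \eqref{LDP}, the corresponding cubes $Q$ are regular except with probability $e^{-c\ell^{d+2}}$. Applying Proposition \ref{prop:key} to each of them gives
\begin{equation}\label{top}
\PP(\mathcal T^c)\le e^{-c\ell^{d+2}}.
\end{equation}

\begin{lemma}\label{lem:bad}
Let $Z$ be a set of $k$ bulk points, and let $\mathcal B$ be the union of the cubes $Q(z,2L)$ over those $z\in Z$ for which $Q(z,L)$ is not calm. Then
\[
\EE\big[\one_{\mathcal T}\,e^{c\,\en_1(\mathcal B)}\big]\le2^k.
\]
In particular, for every bulk point $z$,
\begin{equation}\label{reg}
\PP\big(Q(z,L)\text{ is not regular}\big)\le Ce^{-cL^{d+2}}.
\end{equation}
\end{lemma}

\begin{proof}
On $\mathcal T$, every cube centred at a bulk point with half-side in $[\ell_0/256,\ell_0]$ is calm. If $Q(z,L)$ is not calm, let $L_z/4$ be the largest number $4^iL\le\ell_0$, $i\ge0$, for which $Q(z,4^iL)$ is not calm. Then $Q(z,L_z)$ and $Q(z,4L_z)$ are calm, while $\en_1(Q(z,L_z)^\circ)\ge c_3(L_z/4)^{d+2}$.

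By Vitali's lemma there is a disjoint subfamily $Q(z_j,L_j)$ of the cubes $Q(z,L_z)$ such that the cubes $Q(z_j,3L_j)$ cover $\mathcal B$. Since $Q(z_j,4L_j)$ is calm, $\en_1(\mathcal B)\le C\sum_jL_j^{d+2}$.

By Proposition \ref{prop:key} with $\eta=1$, a given family is selected with probability at most $\prod_je^{-2c'L_j^{d+2}}$, provided $L_0$ is large. Summing over all families,
\[
\EE\Big[\one_{\mathcal T}\exp\Big(c'\sum_jL_j^{d+2}\Big)\Big]\le\Big(1+\sum_{i\ge1}e^{-c'(4^iL)^{d+2}}\Big)^k\le2^k.
\]
The case $k=1$, together with \eqref{top}, gives \eqref{reg}.
\end{proof}

\section{Proof of Theorems \ref{thm:exp} and \ref{thm:JLM}}\label{sec:exp}

\subsection{Exponential moments}

We may assume that $\phi$ is not constant and that $\|\phi\|_\infty\le Cw\ell$, after subtracting a constant in (T). Fix $\theta$ and a large $M$. Choose $L\in[Mw,2Mw]$, with $\ell/2L$ an integer in (T). For $s\in[0,2L)^d$, let $\mathcal Q_s$ be the set of cubes $Q(z,L)$ with $z\in s+2L\mathbb Z^d$ that meet $D$. Their number is at most $k=C|D|w^{-d}$.

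Any given point lies in an inner cube $Q^\circ$ for a fraction $p=(1-4\theta)^d$ of the shifts $s$. Smearing a particle changes its contribution to $F(\phi)$ by at most $w$, and only if it lies in $D$. By \eqref{gauss}, $F(\phi)$ is therefore at most the average over $s$ of
\[
\sum_{Q\in\mathcal Q_s}\Big(\frac1p\int_{Q^\circ}|\nabla\phi|\,|E_1|+wX(Q)\Big).
\]
If $Q$ is calm, its term is at most
\[
\frac1{2(1-\theta)p^2}\int_Q|\nabla\phi|^2+\frac{1-\theta}2\,\en_1(Q^\circ)+CwL^d.
\]
If $Q$ is not calm, then $L^{d/2+1}\le C\en_1(2Q)^{1/2}$. By the Cauchy--Schwarz inequality and \eqref{count}, its term is then at most $C(w/L)\en_1(2Q)$. These terms add up to at most $CM^{-1}\en_1(\mathcal B)$, with $\mathcal B$ as in Lemma \ref{lem:bad}.

Summing Proposition \ref{prop:key} over the possible sets of calm cubes gives
\[
\EE\exp\Big(\frac\beta2\sum_{Q\in\mathcal Q_s\text{ calm}}\en_1(Q^\circ)\Big)\le2^ke^{CkL^d\log L}.
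\]
We apply Jensen's inequality in $s$, and then H\"older's inequality with exponents $1/(1-\theta)$ and $1/\theta$. If $M$ is large in terms of $\theta$, Lemma \ref{lem:bad} bounds the second factor. We obtain
\[
\log\EE\big[\one_{\mathcal T}e^{\beta F(\phi)}\big]\le\frac\beta{2(1-\theta)p^2}\int|\nabla\phi|^2+C_{\theta,M}\,w|D|.
\]
The event $\mathcal T^c$ contributes $o(1)$ to the expectation, by \eqref{top} and because $|F(\phi)|\le CNw\ell=o(\ell^{d+2})$. Since $\int|\nabla\phi|^2\le w^2|D|$ and $\theta$ is arbitrary, \eqref{exp} follows.

\medskip
Now suppose that $m-\Delta\phi$ is bounded above and below by positive constants. Let $\PP^\phi$ be the gas with potential $V-\phi$. Put $\mu^\phi=\mu-\Delta\phi$ and $F^\phi(\psi)=\int\psi\,d(X-\mu^\phi)$. This gas satisfies \eqref{setting} with $\mu^\phi$ in place of $\mu$. It also satisfies \eqref{LDP}, because $d\PP^\phi/d\PP\le e^{o(\ell^{d+2})}$ and $|\int\psi(\cdot/\ell)\Delta\phi|\le CNw/\ell=o(N)$. Hence \eqref{exp} holds for $\PP^\phi$ and $F^\phi$.

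Since $F(\phi)=F^\phi(\phi)+\int|\nabla\phi|^2$, we have
\[
\EE\,e^{\beta F(\phi)}=\frac{\exp\big(\beta\int|\nabla\phi|^2\big)}{\EE^\phi e^{-\beta F^\phi(\phi)}}.
\]
Applying \eqref{exp} to the denominator gives the matching lower bound. This proves Theorem \ref{thm:exp}.

\subsection{Charge fluctuations}

Put $w=|R-R'|$, $\bar m=m(z)$ and $\Lambda=R^{d-1}w^3$. Then $J(R,R')\asymp\Lambda$, and $m=\bar m+o(1)$ on $B_{CR}$. The test functions below have gradients $O(w)$, supported in annuli of radius $O(R)$ and width $O(w)$. For them, the error in \eqref{exp} is $o(\Lambda)$.

\paragraph{Upper bound.} Take $\phi=\bar m\varphi_{R,R'}$. On $\mathcal A$, the monotonicity of $t\mapsto X(B_t)$ gives
\begin{align*}
F(\phi)&=\int_0^\infty\partial_t\phi\,\big(\mu(B_t)-X(B_t)\big)\,dt\\
&\ge\int_0^\infty\partial_t\phi\,\big(\mu(B_t)-\mu(B_{R'})\big)\,dt=(1+o(1))\int|\nabla\phi|^2.
\end{align*}
By Markov's inequality and \eqref{exp}, $\log\PP(\mathcal A)\le-\beta\bar m^2J(R,R')+o(\Lambda)$.

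\paragraph{Lower bound.} Fix a small $\delta>0$, and let $\pm$ be the sign of $R'-R$. Put
\[
a=R\mp3\delta w,\qquad b=R'\pm\sqrt\delta\,w,\qquad\phi=(1-\delta)\,\bar m\,\varphi_{a,b}*\gamma,
\]
where $\gamma$ is the uniform probability measure on $B(0,\delta w)$. Then $-C_\delta\le\Delta\phi\le(1-\delta)\bar m$, so \eqref{exp} holds for $\PP^\phi$. We apply it to small positive and negative multiples of a test function $\psi$ of the above type. This shows that $F^\phi(\psi)=o(\Lambda)$ in $\PP^\phi$-probability.

Let $t$ lie between $R$ and $R\mp\delta w$. Near $\partial B_t$, the convolution changes $\varphi_{a,b}$ only by a constant, so $\int_{B_t}\Delta\phi=(1-\delta)\bar m\omega_d(t^d-b^d)$. Hence
\[
\mu^\phi(B_t)-\mu(B_{R'})=\bar m\omega_d(b^d-R'^d)+O(\delta wR^{d-1}).
\]
For small $\delta$, this has sign $\pm$ and modulus at least $c\sqrt\delta\,wR^{d-1}$.

Let $\zeta$ be the average of $\one_{B_t}$ over these $t$. Then $\pm(X(B_R)-\int\zeta\,dX)\ge0$. Taking $\psi=w^2\zeta$, we get $F^\phi(\zeta)=o(wR^{d-1})$ in probability, and so $\PP^\phi(\mathcal A)\to1$. Taking $\psi=\phi$, and using \eqref{exp} for the denominator below, we find
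\[
\PP(\mathcal A)=\frac{\EE^\phi\big[\one_{\mathcal A}e^{-\beta F^\phi(\phi)}\big]}{\EE^\phi e^{-\beta F^\phi(\phi)}}\ge\exp\Big(-\frac\beta2\int|\nabla\phi|^2-o(\Lambda)\Big).
\]
Finally, $\frac12\int|\nabla\phi|^2\le\bar m^2J(a,b)=(1+O(\sqrt\delta))\bar m^2J(R,R')$, and we let $\delta\to0$.

If $w=o(R)$, then $J(R,R')\sim|\partial B_R|w^3/6$ and $|\mu(B_{R'})-\mu(B_R)|\sim\bar m|\partial B_R|w$. This gives the last assertion of Theorem \ref{thm:JLM}.

\section{Proof of Theorem \ref{thm:gap} and the largest hole}\label{sec:gap}

From now on $\theta=\frac1{10}$. Let $z$ be a bulk point and $\mathcal H=\{X(B_R)=0\}$. Put
\[
\eta=R^{-1/(d-1)},\qquad L=MR,\qquad Q=Q(z,L),
\]
where $M\ge4$ is a large constant. Then $\eta\le\epsilon_R$ and $\Xi(L,\eta)\le C_MR^{d+1}\epsilon_R$. Let $m_-$ and $m_+$ be the infimum and supremum of $m$ on $B_{R+1}$, so that $m_\pm=m(z)+O(R/\ell)$. The function $\psi_R=(R^2-|x-z|^2)_+/2d$ satisfies
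\[
\int\psi_R=\int|\nabla\psi_R|^2=2\kappa R^{d+2}.
\]

\paragraph{Upper bound.} On $\mathcal H$, the measure $X_\eta$ vanishes on $B_{R-\eta}$. By \eqref{gauss} with $\zeta=\psi_{R-\eta}$ and the Cauchy--Schwarz inequality,
\[
\en_\eta(Q^\circ)\ge2\kappa m_-^2(R-\eta)^{d+2}.
\]
If $M$ is large, the right-hand side is less than $c_2L^{d+2}$, and the probability in \eqref{reg} is negligible. Proposition \ref{prop:key} then gives
\begin{equation}\label{holeup}
\PP(\mathcal H)\le\exp\big(-\beta\kappa m_-^2R^{d+2}+CR^{d+1}\epsilon_R\big).
\end{equation}

\paragraph{Lower bound.} We use the proof of Proposition \ref{prop:key} with the single cube $Q$, and consider the two cases of Step 3.

Suppose first that $v\equiv0$ on $Q^\circ$, so that $\sigma_*=\mu$ there. Let $\xi$ solve $\Delta\xi=m$ in $B_{R+\eta}$, with $\xi=0$ on the boundary and outside. By the maximum principle, $0\le-\xi\le m_+\psi_{R+\eta}$. The measure $\sigma=\sigma_*-\Delta\xi$ is obtained by sweeping the mass in $B_{R+\eta}$ onto the boundary sphere, so it belongs to $\mathcal M$. Moreover $S(\sigma)\subset\mathcal H$. Since $h_*$ is constant on $Q^\circ$, \eqref{quad} gives
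\[
\mathcal E(\sigma)-\mathcal E(\sigma_*)=\frac12\int|\nabla\xi|^2=\frac12\int_{B_{R+\eta}}(-\xi)\,m\le\kappa m_+^2(R+\eta)^{d+2}.
\]
In this case we use \eqref{B}.

In the second case, \eqref{A} shows that $\PP(\Omega_I,\,Q\text{ regular}\,|\,\mathcal F_I)\le e^{C\Xi-\beta c_2L^{d+2}/2}$.

We now average over $\mathcal F_I$ and sum over $I$. For $R\ge R_0$, the second case contributes at most $\frac14$. Therefore
\begin{equation}\label{holelow}
\PP(\mathcal H\,|\,\mathcal F)\ge p\,\Big(\PP(Q\text{ regular}\,|\,\mathcal F)-\frac14\Big),\qquad p=\exp\big(-\beta\kappa m_+^2R^{d+2}-CR^{d+1}\epsilon_R\big).
\end{equation}
By \eqref{reg}, $\PP(\mathcal H)\ge p/2$. This proves Theorem \ref{thm:gap}.

\begin{lemma}\label{lem:hole}
With probability tending to $1$, we have $|\mathcal R_N-r_*|\le C\epsilon_{r_*}$, and every point within distance $2r_*$ of $K_N$ is within distance $\mathcal R_N$ of a particle.
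\end{lemma}

\begin{proof}
Write $\epsilon=\epsilon_{r_*}$, and recall that $\beta\kappa m_0^2r_*^{d+2}=\log N$. The upper bound on $\mathcal R_N$ follows from \eqref{holeup} and a union bound over an $\epsilon$-net of $K_N$.

For the lower bound, take $R=r_*-A\epsilon$ with $A$ large. Choose $k\ge cN(L\log N)^{-d}$ disjoint cubes $Q_j=Q(z_j,L)$, centred at points of $K_N$ within distance $\ell/\log N$ of a minimum point of $m$ on $K_N$. On these cubes $m\le m_0+C/\log N$. So \eqref{holelow} holds for each of them with a common $p\ge N^{-1}\exp(r_*^{d+1}\epsilon)$, and $kp\to\infty$.

Let $\mathcal A_j$ be the event that $Q_j$ is regular and $B(z_j,R)$ is not empty. We apply \eqref{holelow}, distinguishing whether the conditional probability that $Q_j$ is regular exceeds $\frac12$. In both cases, the probability of $\mathcal A_j$ given the particles outside $Q_j$ is at most $1-p/4$. Since $\mathcal A_j$ depends only on the particles in $Q_j$,
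\[
\PP\Big(\bigcap_j\mathcal A_j\Big)\le(1-p/4)^k\to0.
\]
For large $M$, \eqref{reg} shows that all the $Q_j$ are regular with probability tending to $1$. Hence one of the balls $B(z_j,R)$ is empty.

The last assertion is trivial in (T). In (E), the points outside $K_N$ and within distance $2r_*$ of it are covered by $O(N^{1-1/d}r_*)$ unit balls. By \eqref{holeup}, each centre has an empty ball of radius $r_*-2$ around it with probability at most $N^{-1+o(1)}$. A union bound finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:rig}}\label{sec:rig}

Put $\eta=r_*^{-1/(d-1)}$, and tile space by a grid of closed cubes of side between $r_*/2$ and $r_*$.

\subsection{The energy of an obstruction}

The following statement is deterministic.

\begin{proposition}\label{prop:geo}
Let $|r-r_*|\le1$. Suppose that every point within distance $r$ of $K_N$ is at distance less than $r$ from a particle, and that there is no allocation of range $r$. Then there is a connected open set $\Gamma$ within distance $r$ of $K_N$ with the following properties.
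\begin{itemize}
\item[(a)] If $\Gamma$ meets $k$ cubes of the grid, then $\en_\eta(\Gamma)\ge ckr^{d+2}$.
\item[(b)] If $\operatorname{diam}\Gamma\le\ell_0$, then $\en_\eta(\Gamma)\ge(\inf_\Gamma m)^2\big(2\kappa(r-\eta)^{d+2}+cr^{d+1}\big)$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: Hall's condition.} We use the following consequence of Hoffman's circulation theorem \cite{Sch}. Consider a finite bipartite graph with nonnegative vertex weights and some marked vertices. Suppose that every set of marked vertices on one side weighs at most as much as its set of neighbours. Then there are nonnegative edge weights whose sum at each vertex is at most the weight of that vertex, with equality at the marked vertices.

On one side we take the particles, with weight $1$. On the other side we take the atoms of the partition generated by $K_N$ and the balls $B(x_i,r)$, weighted by $\mu$. A particle is joined to the atoms in its ball, and we mark the particles and atoms lying in $K_N$. As $\mu$ has no point masses, a solution would give an allocation. Therefore one of the following holds.
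\begin{itemize}
\item[(i)] There is a set $O$ of particles in $K_N$ with $\mu\big(\bigcup_{o\in O}B(o,r)\big)<\#O$.
\item[(ii)] There is a compact set $A_0\subset K_N$ with $X(\{\dist(\cdot,A_0)<r\})<\mu(A_0)$. In this case we put $O=\{\dist(\cdot,A_0)\ge r\}$.
\end{itemize}
In both cases, let $A$ be the complement of $\bigcup_{o\in O}B(o,r)$, and put $\rho=\dist(\cdot,A)$. Then $\rho\ge r$ on $O$. In case (ii) we also have $A\supset A_0$, and so $\{\rho\ge r\}=O$. The layer $\{0<\rho<r\}$ lies within distance $r$ of $K_N$.

Let $\tau$ be a Lipschitz function with values in $[0,r]$ which equals $0$, or equals $r$, outside a compact subset of $\mathcal O_N$. Define, in these two cases respectively,
\[
\operatorname{def}(\tau)=X(\tau=r)-\mu(\tau>0),\qquad\operatorname{def}(\tau)=\mu(\tau=0)-X(\tau<r).
\]
On the torus the two expressions agree. By (i) or (ii), $\operatorname{def}(\min(\rho,r))>0$.

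\medskip
\emph{Step 2: selecting a component.} Let $\Phi(t)=((r-\eta)^2-t^2)_+/2d$. Applying \eqref{gauss} for the unsmeared field $E_0$ to $\Phi(\tau)-\Phi(0)$ or to $\Phi(\tau)$ gives
\begin{equation}\label{ident}
\Phi(0)\operatorname{def}(\tau)=\int_{\{0<\tau<r\}}\Big(E_0\cdot\nabla\Phi(\tau)\,dx-\Phi(\tau)\,d\mu-\big(\Phi(0)-\Phi(\tau)\big)\,dX\Big).
\end{equation}
Put $\psi=\Phi(\rho)$. Taking $\tau=\min(\rho,r)$, we find a connected component $\Gamma$ of the layer such that
\begin{equation}\label{sel}
\int_\Gamma E_0\cdot\nabla\psi>\int_\Gamma\psi\,d\mu+\int_\Gamma(\Phi(0)-\psi)\,dX.
\end{equation}
On $\partial\Gamma$, the function $\rho$ takes only the values $0$ and $r$.

We claim that
\begin{equation}\label{flux}
\int_\Gamma E_\eta\cdot\nabla\psi\ge\int_\Gamma\psi\,d\mu.
\end{equation}
The difference $E_\eta-E_0$ is a sum of fields $e_i$ supported in the balls $B(x_i,\eta)$. For $\zeta$ Lipschitz near such a ball, $\int e_i\cdot\nabla\zeta=\zeta(x_i)-\zeta*\gamma_\eta(x_i)$. By \eqref{sel}, it suffices to show that
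\[
t_i=\int_\Gamma e_i\cdot\nabla\psi+\one_\Gamma(x_i)\big(\Phi(0)-\psi(x_i)\big)\ge0\qquad\text{for every }i.
\]
If $\rho(x_i)<r/2$, take $\zeta=\one_\Gamma(\psi-\Phi(0))$. Then $t_i=-\zeta*\gamma_\eta(x_i)\ge0$.

If $\rho(x_i)\ge r/2$, take $\zeta=\one_\Gamma\psi$. Then $t_i=\one_\Gamma(x_i)\Phi(0)-\zeta*\gamma_\eta(x_i)$, which is nonnegative if $x_i\in\Gamma$. If $x_i\notin\Gamma$, then $\zeta$ vanishes on $B(x_i,\eta)$. Indeed, a point $y$ of this ball with $\zeta(y)>0$ would satisfy $\eta<\rho(y)<r-\eta$, and so $x_i\in B(y,\eta)\subset\Gamma$. This proves \eqref{flux}.

\medskip
\emph{Step 3: from flux to energy.} Locally, $\rho^2-|x|^2$ is an infimum of affine functions, so $\Delta(\rho^2/2)\le d$ in the sense of distributions. (This is a form of Kneser's inequality for parallel sets \cite{Kn}.) We test this inequality against $\one_\Gamma\psi\min(1,\rho/s)$ and let $s\to0$. The term containing the gradient of $\rho/s$ is at most $\Phi(0)|\{0<\rho<s\}|$ in modulus, which tends to $0$. Since $\rho\nabla\rho=-d\,\nabla\psi$ where $\psi>0$, we obtain $\int_\Gamma|\nabla\psi|^2\le\int_\Gamma\psi$. With \eqref{flux} and the Cauchy--Schwarz inequality, this gives
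\begin{equation}\label{enlow}
\en_\eta(\Gamma)\ge\big(\inf_\Gamma m\big)^2\int_\Gamma\psi\,dx.
\end{equation}

Every $x\in\Gamma$ is within distance $r$ of a point $x'\in\Gamma$ with $\rho(x')=r/2$. If $\rho(x)>r/2$, we find $x'$ by moving towards a nearest point of $A$. If $\rho(x)<r/2$, we move towards a point $o\in O$ with $|x-o|<r$. The ball $B(x',r/4)$ lies in $\Gamma$, and $\psi\ge cr^2$ on it. Hence $\int_\Gamma\psi\ge ckr^{d+2}$, which proves (a).

\medskip
\emph{Step 4: small components.} Suppose that $\operatorname{diam}\Gamma\le\ell_0$, so that $\Gamma$ can be regarded as a subset of $\R^d$. The field $\one_\Gamma\nabla\rho$ is locally a gradient: it is the gradient of $\one_\Gamma\rho$ where $\rho<r$, and of $\one_\Gamma(\rho-r)$ where $\rho>0$. It is therefore the gradient of a $1$-Lipschitz function $\tau$ on $\R^d$. As $\Gamma$ is connected, we can arrange that $\tau=\rho$ on $\Gamma$.

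Off $\Gamma$, the function $\tau$ takes only the values $0$ and $r$, and it is constant outside a ball containing $\Gamma$. So $\{0<\tau<r\}=\Gamma$, and \eqref{ident} and \eqref{sel} give $\operatorname{def}(\tau)>0$. Put $\mathsf v(t)=|\{0<\tau\le t\}|$ for $0<t<r$. There are two cases.

Suppose that $\tau=r$ at infinity. Take $y\in\partial\Gamma$ with $\rho(y)=0$. By assumption $B(y,r)$ contains a particle, and $\tau<r$ at this particle. Since $\operatorname{def}(\tau)>0$, it follows that $\mu(\tau=0)>1$. Thus $|\{\tau=0\}|=\omega_da^d$ with $a\ge(\omega_dm_2)^{-1/d}$. The set $\{\tau\le t\}$ contains the $t$-neighbourhood of $\{\tau=0\}$. By the Brunn--Minkowski inequality,
\begin{equation}\label{BM}
\mathsf v(t)\ge\omega_d\big((a+t)^d-a^d\big)\ge\omega_d\big(t^d+d\,a\,t^{d-1}\big).
\end{equation}

Suppose instead that $\tau=0$ at infinity. Since $\operatorname{def}(\tau)>0$, the set $\{\tau=r\}$ is not empty. Hence $|\{\tau>t\}|=\omega_da^d$ with $a=a(t)\ge r-t$. The set $\{\tau>0\}$ contains the $t$-neighbourhood of $\{\tau>t\}$, and \eqref{BM} holds again.

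In both cases $a\ge c$ for $t\le r/2$. Therefore
\[
\int_\Gamma\psi\,dx=\frac1d\int_0^{r-\eta}t\,\mathsf v(t)\,dt\ge2\kappa(r-\eta)^{d+2}+cr^{d+1}.
\]
Together with \eqref{enlow}, this proves (b).
\end{proof}

\subsection{Excluding obstructions}

\begin{lemma}\label{lem:global}
Each of the following holds with probability tending to $1$.
\begin{itemize}
\item[(a)] For any fixed $M$, every bulk point $z$ satisfies
\[
\frac\beta2\,\en_\eta(Q(z,Mr_*))\le\log N+C_Mr_*^{d+1}\epsilon_{r_*}.
\]
\item[(b)] For all $k$, every connected union $\Gamma'$ of $k$ grid cubes centred at bulk points satisfies
\[
\en_\eta(\Gamma')\le C\big(\log N+kr_*^{d+1}\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Fix a $1$-net of the bulk points, with $O(N)$ elements, that contains the centres of the relevant grid cubes. Let $L=M'r_*$, where $M'$ is a large constant. By \eqref{reg}, with probability tending to $1$, all cubes $Q(z,L)$ centred on the net are regular. We may also assume that $\frac\beta2c_2L^{d+2}\ge2\log N$.

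Recall that $\Xi(L,\eta)\le C_{M'}r_*^{d+1}\epsilon_{r_*}$. Proposition \ref{prop:key} for a single cube and a union bound over the net then give
\begin{equation}\label{single}
\frac\beta2\,\en_\eta(Q(z,L)^\circ)\le\log N+C_{M'}r_*^{d+1}\epsilon_{r_*}<\frac\beta2c_2L^{d+2}
\end{equation}
for all $z$ in the net. Taking $M'\ge4M$ proves (a).

For (b), fix one admissible $M'$. Each grid cube with centre $z$ lies in $Q(z,L)^\circ$. Colour the grid cubes with a bounded number of colours, so that the cubes $Q(z,L)$ of the same colour are disjoint. Fix a connected family of $k$ grid cubes and a colour. By Proposition \ref{prop:key}, the probability that all the corresponding cubes $Q$ of this colour are regular and that
\[
\frac\beta2\sum_Q\min\big\{\en_\eta(Q^\circ),c_2L^{d+2}\big\}>2\log N+kr_*^{d+1}
\]
is at most $N^{-2}\exp(-kr_*^{d+1}/2)$. There are at most $NC^k$ connected families of $k$ cubes, so we can sum over the families, the colours and $k$. By \eqref{single}, each minimum equals $\en_\eta(Q^\circ)$. Adding the contributions of the colours proves (b).
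\end{proof}

We can now finish the proof. We work on the events of Lemma \ref{lem:hole} and Lemma \ref{lem:global}, with a constant $M$ chosen below. Suppose that $\mathcal W_N>\mathcal R_N$. Choose $r$ with
\[
\mathcal R_N<r<\min(\mathcal W_N,\ \mathcal R_N+\epsilon_{r_*}).
\]
Then $r=r_*+O(\epsilon_{r_*})$, and Proposition \ref{prop:geo} provides a set $\Gamma$. If it meets $k$ grid cubes, then Proposition \ref{prop:geo}(a) and Lemma \ref{lem:global}(b) give
\[
ckr_*^{d+2}\le C\big(r_*^{d+2}+kr_*^{d+1}\big).
\]
So $k$ is bounded by a constant that does not depend on $M$. We can therefore fix $M$ in advance so that $\Gamma\subset Q(z,Mr_*)$ for some bulk point $z$.

Since $\inf_\Gamma m\ge m_0-Cr/\ell$, Proposition \ref{prop:geo}(b) and Lemma \ref{lem:global}(a) now give
\[
\log N+cr_*^{d+1}-Cr_*^{d+1}\epsilon_{r_*}\le\frac\beta2\,\en_\eta(\Gamma)\le\log N+C_Mr_*^{d+1}\epsilon_{r_*}.
\]
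This is impossible for large $N$, because $\epsilon_{r_*}\to0$. Hence $\mathcal W_N=\mathcal R_N$ with probability tending to $1$. Together with Lemma \ref{lem:hole}, this proves Theorem \ref{thm:rig}.

\end{document}
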